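\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools,enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathsf{T}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\st}{st}

\begin{document}
\title{Inapproximability of Tensor Nuclear Norm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Friedland and Lim proved that the nuclear norm of a higher-order tensor is NP-hard to compute to high accuracy. We show that it remains hard when a multiplicative error of almost polynomial size is allowed. Fix an order $d\ge3$, a base field $\R$ or $\C$, and $\varepsilon>0$. Unless 3SAT with $m$ clauses can be solved in time $\exp(m^{c})$ for some $c<1$, no polynomial-time algorithm approximates the nuclear norm of a nonnegative symmetric $d$-tensor of dimension $n$ within a factor $\exp((\log n)^{1-\varepsilon})$. We prove the same for the spectral norm, where the known factor was $\exp((\log n)^{1/2-\varepsilon})$. Under the same hypothesis, separable states cannot be told apart in polynomial time from states at trace distance $1-\varepsilon$ from all separable states. With no hypothesis, we show that nuclear norm and separability are NP-hard under many-one reductions. The proofs rest on an exact Motzkin--Straus identity for tensors indexed by the cliques of a graph, together with secret sharing.
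\end{abstract}
\maketitle

\section{Introduction}

Let $\F$ be $\R$ or $\C$. The nuclear norm of a $d$-tensor $A\in(\F^n)^{\otimes d}$ is
\[
\|A\|_{*,\F}=\min\Bigl\{\sum_{i=1}^r\|x_{1,i}\|\cdots\|x_{d,i}\| : A=\sum_{i=1}^r x_{1,i}\otimes\dots\otimes x_{d,i},\; x_{j,i}\in\F^n,\; r\in\mathbb{N}\Bigr\},
\]
where $\|\cdot\|$ is the Euclidean norm. Its dual is the spectral norm $\|\cdot\|_{\sigma,\F}$. Friedland and Lim \cite[Section~8]{FL} proved that computing the nuclear norm is NP-hard for $d\ge3$ over $\R$ and for $d\ge4$ over $\C$. They start from the hardness of the spectral norm \cite{HL} and use a Turing reduction between a norm and its dual \cite{FLdual}.

That reduction needs very accurate values of the norm. It says nothing about approximation within a factor of two, and we know of no earlier lower bound for that problem. On the algorithmic side, both norms can be approximated in polynomial time within a factor $O((n/\log n)^{(d-2)/2})$ \cite{HHJL}, and weak membership in the nuclear norm ball can be decided in polynomial time at constant Hilbert--Schmidt accuracy \cite{BM}. In this article we give a direct reduction from 3SAT to the nuclear norm, with a gap that can be made almost polynomial in $n$.

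\subsection{An identity for the spectral norm, and its dual use}

In Section~\ref{sec:ms} we take a nonnegative $2\times\dots\times2$ tensor $\tau$, with a few prescribed entries, and a graph $G$. From these we build a tensor $\tau[G]$ indexed by the cliques of $G$, and we prove that
\begin{equation}\label{eq:intro}
\|\tau[G]\|_\sigma=\|\tau\|_\sigma^{\omega(G)},
\end{equation}
where $\omega(G)$ is the clique number. The proof is the mass-shifting argument of Motzkin and Straus \cite{MS}, whose theorem is also used in \cite{HL,FL}. The difference is that $\omega(G)$ now appears in an exponent. For a suitable $\tau$ we may discard all cliques with more than $k$ vertices and still retain a gap of $\exp(\Omega(k^2/\omega(G)))$. This is the scale of the birthday paradox, which was exploited for related problems in \cite{ABDFS,AIM}, and by Manurangsi \cite{Man} to obtain almost polynomial hardness for densest $k$-subgraph.

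The nuclear norm poses a further difficulty. A tensor of small nuclear norm is an average of rank-one tensors. Here these are built from maximum cliques, and the reduction has to write down their average without knowing any maximum clique. In Section~\ref{sec:hide} we arrange this by splitting each Boolean variable into random shares, so that the entries we need do not depend on the satisfying assignment. The idea comes from zero-knowledge proofs. Feige and Kilian \cite{FK} used it to pass from clique number to chromatic number, and Broadbent and Grilo \cite{BG} used it to turn a Turing reduction into a many-one reduction for the consistency of local density matrices. Section~\ref{sec:two} combines the two constructions.

\subsection{Computational consequences}

Lower bounds for approximating the spectral norm have usually been stated under the Exponential Time Hypothesis (ETH). Two recent preprints claim to refute ETH; see \cite[Section~2.5]{Gas}. We do not assume it. Our theorems are unconditional implications, and we draw lower bounds from the following weaker statement, called \emph{weak ETH} (cf.\ \cite{Bar}):
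\begin{quote}
There is no $c<1$ such that 3SAT with $m$ clauses can be decided in time $\exp(O(m^c))$.
\end{quote}
By the account in \cite{Gas}, the claimed algorithms save at most a logarithmic factor in the exponent, so they do not affect weak ETH.

In Sections~\ref{sec:np}--\ref{sec:sep} we prove the following, for every $d\ge3$ and over both fields.
\begin{enumerate}[\upshape (i)]
\item The nuclear norm of a nonnegative symmetric $d$-tensor is NP-hard under many-one reductions. So is the separability of a bipartite state, at inverse polynomial accuracy.
\item Under weak ETH, neither the nuclear nor the spectral norm of such a tensor can be approximated within a factor $\exp((\log n)^a)$ in time $\exp(O((\log n)^b))$, whenever $0\le a<1\le b$ and $a+b<2$. If 3SAT has no algorithm with running time $\exp(O(m/(\log m)^B))$ for some constant $B$, then the factor excluded for polynomial time improves to $n^{1/(\log\log n)^{O(1)}}$.
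\item Under weak ETH, for every $\varepsilon>0$, separable states on $\C^n\otimes\C^n$ cannot be distinguished from states at trace distance at least $1-\varepsilon$ from all separable states in time $\exp(O((\log n)^{2-\varepsilon}))$.
\end{enumerate}
The statements about norms also hold for the positive semidefinite, bisymmetric, nonnegative $4$-tensors singled out in \cite{FL}.

The main result is (ii). For the spectral norm, the best earlier worst-case bounds that we know are those of Harrow and Montanaro \cite{HM} and Barak et al.\ \cite{BBHKSZ}. They cover the range $2a+b<2$, which for polynomial time means $a<1/2$. Lower bounds from average-case conjectures are given in \cite{THZ}. For the nuclear norm, (ii) appears to be new even when the factor is a constant.

Statement (i) strengthens the Turing reductions of \cite{FL} for the nuclear norm and of \cite{Gur,Gha} for separability. The question of a many-one reduction for separability is raised in \cite{Ioa}. As for (iii), Harrow and Montanaro \cite{HM} obtained this running time bound for optimizing over separable states to constant accuracy. They deduced hardness of membership in convex sets that approximate the separable states. An algorithm for the promise problem in (iii) need not accept a convex set. The best known algorithm for that problem takes time $\exp(\widetilde O(\sqrt n))$ \cite{JWX}.

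We do not prove that constant-factor approximation is NP-hard, which is open for the spectral norm as well (see \cite{AHR}). Nor do we exclude a factor $n^{c}$ for a fixed $c>0$.

\section{Spectral norm, nuclear norm, and separability}\label{sec:norms}

We write $\langle\cdot,\cdot\rangle$ for the entrywise inner product and $\|\cdot\|$ for the corresponding Hilbert--Schmidt norm. The spectral norm is
\[
\|T\|_{\sigma,\F}=\max\bigl\{|\langle T,x_1\otimes\dots\otimes x_d\rangle| : x_j\in\F^n,\;\|x_j\|=1\bigr\}.
\]
The definitions give
\begin{equation}\label{eq:dual}
|\langle A,T\rangle|\le\|A\|_{*,\F}\|T\|_{\sigma,\F},\qquad\text{and}\qquad \|A\|_{*,\C}\le\|A\|_{*,\R}\quad\text{for real }A.
\end{equation}
If $T$ has nonnegative entries, then replacing each $x_j$ by its vector of absolute values does not decrease the objective. So the maximum is attained at nonnegative vectors and is the same over both fields, and we write $\|T\|_\sigma$. If $T$ is symmetric, Banach's theorem \cite{Ban} says that the maximum is attained with $x_1=\dots=x_d$. Passing to a principal subtensor does not increase either norm. Enlarging $n$ by padding with zeros changes neither norm.

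For a $4$-tensor $B=(b_{ijkl})$, let $M(B)$ be the $n^2\times n^2$ matrix with entry $b_{ijkl}$ in row $(i,j)$ and column $(k,l)$. We call $B$ \emph{doubly nonnegative} if its entries are nonnegative and $M(B)$ is symmetric positive semidefinite. In the terminology of \cite{FL}, such a tensor is bi-Hermitian, bisymmetric, bi-positive semidefinite, and nonnegative.

A \emph{state} on $\C^n\otimes\C^n$ is a positive semidefinite matrix of trace one. It is \emph{separable} if it is a convex combination of matrices $xx^*\otimes yy^*$ with $x,y$ unit vectors. A separable state, read as a $4$-tensor, has complex nuclear norm at most one. The \emph{trace distance} between states is $\frac12\|\rho-\rho'\|_1$, where $\|\cdot\|_1$ is the sum of singular values. It is at least $\tr(W(\rho-\rho'))$ for every orthogonal projector $W$. Padding a state with zeros preserves separability. It does not decrease the distance to the separable states, because local channels can undo the padding.

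Logarithms are natural. The order $d\ge3$ is fixed, and implied constants may depend on it.

\section{Analogue of the Motzkin--Straus theorem for higher-order tensors}\label{sec:ms}

\begin{definition}
A \emph{seed} is a $d$-tensor $\tau=(\tau_b)_{b\in\{0,1\}^d}$ with nonnegative entries such that $\tau_{0\cdots0}=1$, and $\tau_b=0$ whenever $b$ contains exactly one $1$.

Let $G$ be a simple graph. The $d$-tensor $\tau[G]$ is indexed in each mode by the cliques of $G$, including the empty clique. Given cliques $S_1,\dots,S_d$, put $U=S_1\cup\dots\cup S_d$. For $v\in U$, let $b(v)\in\{0,1\}^d$ have a $1$ in position $j$ exactly when $v\in S_j$. Then
\[
\tau[G]_{S_1\cdots S_d}=\begin{cases}\prod_{v\in U}\tau_{b(v)}&\text{if $U$ is a clique},\\0&\text{otherwise}.\end{cases}
\]
\end{definition}

For the complete graph $K_r$, the tensor $\tau[K_r]$ is the $r$th Kronecker power of $\tau$. In this case the next theorem is the known multiplicativity of the spectral norm of nonnegative tensors \cite{ZCH}.

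\begin{theorem}\label{thm:ms}
For every seed $\tau$ and every graph $G$, we have $\|\tau[G]\|_\sigma=\|\tau\|_\sigma^{\omega(G)}$.
\end{theorem}
\begin{proof}
Put $\theta=\|\tau\|_\sigma\ge1$. We first treat $K_r$ by induction, the case $r=0$ being trivial. Split a nonnegative vector $x_j$ into $x_j^1$ and $x_j^0$, according to whether the index contains the last vertex or not. Then
\[
\Bigl\langle\tau[K_r],\bigotimes_jx_j\Bigr\rangle
=\sum_b\tau_b\Bigl\langle\tau[K_{r-1}],\bigotimes_jx_j^{b_j}\Bigr\rangle
\le\theta^{r-1}\sum_b\tau_b\prod_j\|x_j^{b_j}\|\le\theta^r\prod_j\|x_j\|.
\]
Kronecker powers of maximizers for $\tau$ give equality. Since $\tau[K_{\omega(G)}]$ is a principal subtensor of $\tau[G]$, we obtain $\|\tau[G]\|_\sigma\ge\theta^{\omega(G)}$.

For the reverse inequality, let $P(x)=\langle\tau[G],x_1\otimes\dots\otimes x_d\rangle$. By the arithmetic--geometric mean inequality, $\|\tau[G]\|_\sigma$ is the maximum of $P$ over nonnegative $x=(x_1,\dots,x_d)$ with $\sum_j\|x_j\|^2=d$. For such an $x$ and a vertex $v$, put
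\[
\alpha_v=\sum_{j=1}^d\sum_{S\ni v}x_{j,S}^2.
\]
Choose a maximizer for which $V_0=\{v:\alpha_v>0\}$ has the fewest elements.

Suppose that two distinct vertices $v,w\in V_0$ are not adjacent, so that no clique contains both. For $s,t\ge0$, obtain $x(s,t)$ from $x$ by multiplying the coordinates with $v\in S$ by $\sqrt s$ and those with $w\in S$ by $\sqrt t$. This point is feasible along the segment $\alpha_vs+\alpha_wt=\alpha_v+\alpha_w$, which contains $(1,1)$. A nonzero entry of $\tau[G]$ involves at most one of $v$ and $w$, and that vertex lies in at least two of the indices $S_j$. Hence
\[
P(x(s,t))=c_0+\sum_{i=2}^d\bigl(c_is^{i/2}+c_i't^{i/2}\bigr)
\]
with nonnegative coefficients. This function is convex, so an endpoint of the segment is also a maximizer. At that endpoint $s=0$ or $t=0$, which makes $V_0$ smaller, a contradiction.

Thus $V_0$ is a clique and every $x_j$ is supported on subsets of $V_0$. The case of complete graphs gives $P(x)\le\theta^{|V_0|}\le\theta^{\omega(G)}$.
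\end{proof}

We next choose a seed whose maximizer is close to the first basis vector. The maximizers for $\tau[G]$ then put most of their weight on small cliques. For $0<q<1$ put
\begin{equation}\label{eq:param}
u=\frac{2q}{d-2q},\qquad\kappa=\frac{d-2q}{2(1-q)},\qquad\text{so that}\qquad\kappa u=\frac q{1-q}.
\end{equation}
Let $\tau_q$ be the symmetric seed with entry $\kappa/\binom d2$ at each string with exactly two $1$'s, and entry $0$ at each string with more.

\begin{lemma}\label{lem:seed}
The norm $\theta=\|\tau_q\|_\sigma$ satisfies $\theta=(1-q)^{-1}(1+u)^{-d/2}$ and $\log\theta\ge q^2/6$.
\end{lemma}
\begin{proof}
By Banach's theorem, $\theta=\sup_{t\ge0}(1+\kappa t)(1+t)^{-d/2}$. The derivative of this function has the sign of
\[
2\kappa-d-(d-2)\kappa t=(d-2)\kappa(u-t).
\]
So the maximum is at $t=u$, where $1+\kappa u=(1-q)^{-1}$. Since $(1+u)^{-1}=1-2q/d$,
\[
\log\theta=\sum_{j\ge2}\Bigl(1-\Bigl(\frac2d\Bigr)^{j-1}\Bigr)\frac{q^j}j\ge\frac{q^2}6.\qedhere
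\]
\end{proof}

\section{Cliques that hide a satisfying assignment}\label{sec:hide}

Let $\varphi$ be a 3-CNF formula with $m$ clauses, each on three distinct variables. Let $g$ be the least number of clauses violated by an assignment. We rewrite $\varphi$ as a system of equations over $\F_2$, using additive shares as in \cite{ISW} and parity constraints of Tseitin type \cite{Tse}. We then take the consistency graph of the system as in \cite{FGLSS}.

Put $h=d+1$ and $[h]=\{1,\dots,h\}$. The system has two kinds of unknown bits.
\begin{enumerate}[\upshape (i)]
\item For each variable $i$ there are \emph{shares} $z_{i,1},\dots,z_{i,h}$. They represent the value $x_i=z_{i,1}+\dots+z_{i,h}$.
\item For each clause $C$ and each unordered pair of distinct $a,a'\in[h]^3$ there is a \emph{mask} $r_{C,\{a,a'\}}$.
\end{enumerate}
Let $C$ have variables $i_1,i_2,i_3$. Choose $c_1,c_2,c_3\in\F_2$ so that $C$ is violated exactly when $\prod_l(x_{i_l}+c_l)=1$. For $a=(a_1,a_2,a_3)\in[h]^3$, define
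\[
f_{C,a}=\prod_{l=1}^3\bigl(z_{i_l,a_l}+c_l\mathbf{1}[a_l=1]\bigr),\qquad\text{so that}\qquad\sum_af_{C,a}=\prod_{l=1}^3(x_{i_l}+c_l).
\]
We call the pair $(C,a)$ a \emph{site}. There are $N=h^3m$ sites. The equation of the site $(C,a)$ is
\begin{equation}\label{eq:site}
\sum_{a'\ne a}r_{C,\{a,a'\}}=f_{C,a}.
\end{equation}
A site \emph{reads} the three shares and the $h^3-1$ masks in its equation. Each mask of $C$ occurs in two equations. So the sum of the $h^3$ equations of $C$ says exactly that $C$ is satisfied.

A vertex of the graph $G$ is a site together with an assignment to the bits it reads that satisfies \eqref{eq:site}. Two vertices are adjacent if their sites differ and their assignments agree on all common bits. The graph has $2^{h^3+1}N=O(m)$ vertices.

A clique $U$ has at most one vertex at each site, and we write $\st(U)$ for its set of sites. For a set of sites $\Sigma$, let $\beta(\Sigma)$ be the number of bits read by sites in $\Sigma$. The cliques with $\st(U)=\Sigma$ correspond to the assignments to these bits that satisfy the equations of $\Sigma$.

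\begin{lemma}\label{lem:omega}
We have $\omega(G)\le N-g$.
\end{lemma}
\begin{proof}
Extend the assignment given by a clique to all bits. The resulting $x$ violates at least $g$ clauses. For each of them, some equation \eqref{eq:site} fails, and the site of that equation is missing from the clique.
\end{proof}

Let $\mathcal N_i$ be the set of sites whose clause contains the variable $i$. Call $\Sigma$ \emph{light} if $|\Sigma\cap\mathcal N_i|\le d$ for all $i$. For a clique $U$, put
\[
p(U)=2^{|U|-\beta(\st(U))}.
\]
This number can be computed without knowing whether $\varphi$ is satisfiable.

\begin{lemma}\label{lem:hide}
\begin{enumerate}[\upshape (i)]
\item For every $\varphi$ and every light $\Sigma$, the sum of $p(U)$ over the cliques with $\st(U)=\Sigma$ is $1$.
\item If $\varphi$ is satisfiable, then there is a random clique $K$ with $N$ vertices such that $\Pr[U\subseteq K]=p(U)$ for every clique $U$ with $\st(U)$ light.
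\end{enumerate}
\end{lemma}
\begin{proof}
Fix a light $\Sigma$. It contains at most $d<h^3$ sites of each clause $C$, so we may choose $a_C$ with $(C,a_C)\notin\Sigma$. Call the masks $r_{C,\{a,a_C\}}$ \emph{dependent} and all other bits \emph{free}. For $a\ne a_C$, the equation of $(C,a)$ contains exactly one dependent bit and determines it from free bits. Different sites of $\Sigma$ have different dependent bits. So $\Sigma$ reads $\beta(\Sigma)-|\Sigma|$ free bits, and each assignment to them gives exactly one clique with site set $\Sigma$. This proves (i).

For (ii), fix a satisfying assignment $x$. Independently for each $i$, choose the shares of $i$ uniformly subject to their sum being $x_i$. Then, independently for each clause, choose its masks uniformly among the solutions of its $h^3$ equations. Such solutions exist. Indeed, the free masks can be chosen arbitrarily and the dependent masks solved for. The remaining equation at $(C,a_C)$ then holds because $C$ is satisfied. All $N$ equations now hold, which gives a clique $K$ whose distribution does not depend on $\Sigma$.

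This description of the solutions also shows that the free masks are uniform and independent of the shares. A site reads one share of $i$ if it lies in $\mathcal N_i$, and none otherwise. So $\Sigma$ reads at most $d=h-1$ shares of each variable, and these shares are uniform and independent. Hence the free bits read by $\Sigma$ are uniformly distributed. The restriction of $K$ to $\Sigma$ is therefore uniform over the $2^{\beta(\Sigma)-|\Sigma|}$ cliques with that site set.
\end{proof}

\section{A pair of tensors for a formula}\label{sec:two}

Fix an integer $k\ge1$ and a rational $q\in(0,1)$, and let $u,\kappa,\theta$ be as in \eqref{eq:param} and Lemma~\ref{lem:seed}. Call a set of sites $\Sigma$ \emph{admissible} if
\[
|\Sigma|\le k\qquad\text{and}\qquad|\Sigma\cap\mathcal N_i|\le2\quad\text{for all }i.
\]
Admissible sets are light, and their subsets are admissible. Put
\[
Z=\sum_{\Sigma\text{ admissible}}u^{|\Sigma|}\le(1+u)^N.
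\]
Let $\pi$ be the probability that a random set, containing each site independently with probability $q$, is admissible.

Let $\mathcal I$ be the set of cliques $S$ with $\st(S)$ admissible. We define two $d$-tensors indexed by $\mathcal I$. The first, $T$, is the principal subtensor of $\tau_q[G]$ on $\mathcal I$. The second, $A$, has entries
\begin{equation}\label{eq:A}
a_{S_1\cdots S_d}=u^{(|S_1|+\dots+|S_d|)/2}\,p(U)
\end{equation}
if $U=S_1\cup\dots\cup S_d$ is a clique and each of its vertices lies in an even number of the $S_j$. All other entries of $A$ are zero. In \eqref{eq:A} the exponent is an integer. Moreover $\st(U)$ is light, because each vertex of $U$ lies in at least two of the $S_j$:
\begin{equation}\label{eq:light}
|\st(U)\cap\mathcal N_i|\le\frac12\sum_{j=1}^d|\st(S_j)\cap\mathcal N_i|\le d.
\end{equation}

Both tensors are symmetric, nonnegative, and rational. We will always take $m\ge2$, $k\le N$, and $q$ with $O(\log m)$ bits. Then $|\mathcal I|\le m^{O(k)}$, the entries have $O(k\log m)$ bits, and $T$, $A$, $Z$ can be computed in time $m^{O(k)}$.

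\begin{theorem}\label{thm:pair}
\begin{enumerate}[\upshape (i)]
\item For every $\varphi$,
\[
\|T\|_\sigma\le\theta^{N-g}\qquad\text{and}\qquad\|A\|_{*,\C}\ge\pi\theta^gZ^{d/2}.
\]
\item If $\varphi$ is satisfiable, then $A$ is a convex combination of tensors $y^{\otimes d}$ with $y$ real and $\|y\|^2=Z$, and
\[
\|T\|_\sigma\ge\pi\theta^N\qquad\text{and}\qquad\|A\|_{*,\R}\le Z^{d/2}.
\]
\end{enumerate}
\end{theorem}
\begin{proof}
We first bound $\langle A,T\rangle$ from below. Let $U$ be a clique with $\st(U)$ admissible. There are $\binom d2^{|U|}$ tuples $(S_1,\dots,S_d)$ with union $U$ in which every vertex occurs exactly twice, and all of them lie in $\mathcal I^d$. Together they contribute $(\kappa u)^{|U|}p(U)$. All other terms of $\langle A,T\rangle$ are nonnegative. By Lemma~\ref{lem:hide}(i), \eqref{eq:param}, and Lemma~\ref{lem:seed},
\begin{equation}\label{eq:AT}
\langle A,T\rangle\ge\sum_{\Sigma\text{ admissible}}\Bigl(\frac q{1-q}\Bigr)^{|\Sigma|}=\frac\pi{(1-q)^N}=\pi\theta^N(1+u)^{dN/2}\ge\pi\theta^NZ^{d/2}.
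\end{equation}

Theorem~\ref{thm:ms} and Lemma~\ref{lem:omega} give $\|T\|_\sigma\le\theta^{N-g}$. The lower bound on $\|A\|_{*,\C}$ then follows from \eqref{eq:dual} and \eqref{eq:AT}. This proves (i).

Now let $\varphi$ be satisfiable. Take $K$ from Lemma~\ref{lem:hide}(ii) and, independently of it, independent uniform signs $\epsilon_v$ for the vertices of $G$. For $S\in\mathcal I$, put
\[
y_S=u^{|S|/2}\,\mathbf 1[S\subseteq K]\prod_{v\in S}\epsilon_v.
\]
Since $K$ has exactly one vertex at every site, $\|y\|^2=Z$. The expectation of $y_{S_1}\cdots y_{S_d}$ vanishes unless $U=\bigcup_jS_j$ is a clique in which every vertex occurs an even number of times. In that case it equals \eqref{eq:A}, by \eqref{eq:light} and Lemma~\ref{lem:hide}(ii). Thus $A=\E\,y^{\otimes d}$ and $\|A\|_{*,\R}\le Z^{d/2}$. Another application of \eqref{eq:dual} and \eqref{eq:AT} gives $\|T\|_\sigma\ge\pi\theta^N$.
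\end{proof}

\begin{corollary}\label{cor:state}
Let $d=4$ and $\rho=M(A)/Z^2$. Then $\tr\rho=1$. If $\varphi$ is satisfiable, then $\rho$ is a separable state and $A$ is doubly nonnegative.
\end{corollary}
\begin{proof}
The union of two admissible sets $\Sigma_1,\Sigma_2$ is light. Pairs $(S_1,S_2)$ with $\st(S_j)=\Sigma_j$ whose union is a clique correspond to cliques with site set $\Sigma_1\cup\Sigma_2$. So Lemma~\ref{lem:hide}(i) gives $\tr M(A)=\sum_{\Sigma_1,\Sigma_2}u^{|\Sigma_1|+|\Sigma_2|}=Z^2$. If $\varphi$ is satisfiable, then $M(A)=\E(yy^\T\otimes yy^\T)$.
\end{proof}

Positive semidefiniteness of a rational matrix can be tested in polynomial time. If $M(A)$ fails the test, then $\varphi$ is unsatisfiable. So in the reductions below with $d=4$, we only need to consider the case where $A$ is doubly nonnegative and $\rho$ is a state.

\section{Nuclear norm is NP-hard under many-one reductions}\label{sec:np}

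The smallest useful value of $k$ already recovers the hardness theorem of \cite{FL} for the nuclear norm, in a stronger form and without the PCP theorem.

\begin{theorem}\label{thm:np}
Let $d\ge3$ and $\varepsilon>0$. The following promise problems are NP-hard under polynomial-time many-one reductions.
\begin{enumerate}[\upshape (i)]
\item Given a rational, nonnegative, symmetric $d$-tensor $B$ of dimension $n$, decide whether $\|B\|_{*,\R}\le1$ or $\|B\|_{*,\C}\ge1+n^{-\varepsilon}$. When $d=4$, we may also require $B$ to be doubly nonnegative.
\item Given a rational state on $\C^n\otimes\C^n$, decide whether it is separable or at trace distance at least $n^{-\varepsilon}$ from every separable state.
\end{enumerate}
\end{theorem}
\begin{proof}
Take $k=2$ and $q=1/(2N^3)$, so that the construction runs in polynomial time. Every set of at most two sites is admissible. Hence $\pi\ge1-(Nq)^3/6=1-q^2/12$. If $\varphi$ is unsatisfiable, then $g\ge1$, and
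\[
\pi\theta^g\ge(1-q^2/12)(1+q^2/6)\ge1+q^2/15.
\]

For (i), compute a rational $R$ with $Z^{d/2}\le R\le(1+q^2/60)Z^{d/2}$ and put $B=A/R$. By Theorem~\ref{thm:pair}, $\|B\|_{*,\R}\le1$ if $\varphi$ is satisfiable, and $\|B\|_{*,\C}\ge1+q^2/30$ otherwise. Pad with zeros until $n^{-\varepsilon}\le q^2/30$. If $d=4$ and $M(A)$ is not positive semidefinite, output $2e_1^{\otimes4}$ instead.

For (ii), take $d=4$ and the matrix $\rho$ of Corollary~\ref{cor:state}. It is a separable state if $\varphi$ is satisfiable. Otherwise, for every separable $\rho'$,
\[
q^2/15\le\|\rho-\rho'\|_{*,\C}\le|\mathcal I|^2\|\rho-\rho'\|\le|\mathcal I|^2\|\rho-\rho'\|_1.
\]
The middle inequality bounds the nuclear norm by the sum of the absolute values of the entries. So the trace distance is at least inverse polynomial in $m$, and we pad as before. If $\rho$ is not positive semidefinite, output a fixed entangled state, suitably padded.
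\end{proof}

\section{Nuclear and spectral norms are hard to approximate}\label{sec:approx}

We use the quasilinear PCP theorem of Dinur \cite{Din}, which builds on \cite{BS}. The bound on occurrences comes from the linear-size reduction in \cite{PY}.

\begin{theorem}[Dinur]\label{thm:pcp}
There are positive constants $\gamma,D,c_0$ and a polynomial-time algorithm that maps a 3-CNF formula $\varphi_0$ with $m_0$ clauses to a 3-CNF formula $\varphi$ with $m=O(m_0(\log m_0)^{c_0})$ clauses, with the following properties. Each clause of $\varphi$ has three distinct variables, and each variable occurs in at most $D$ clauses. If $\varphi_0$ is satisfiable, then so is $\varphi$. Otherwise every assignment violates at least $\gamma m$ clauses of $\varphi$.
\end{theorem}

From now on $\varphi$ is such a formula. Thus $|\mathcal N_i|\le\Delta\coloneqq Dh^3$ for all $i$.

\begin{lemma}\label{lem:gap}
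There is a constant $c>0$ such that, for $1\le k\le cm$ and $q=k/(2N)$,
\[
\pi\theta^{\gamma m}\ge\tfrac12\exp(ck^2/m).
\]
\end{lemma}
\begin{proof}
Take $c$ small enough that $q\le\gamma/(12\Delta^3)$. Let $\Sigma$ be the random set in the definition of $\pi$. Markov's inequality gives $\Pr[|\Sigma|\le k]\ge1/2$. For each of the at most $3m$ variables, $\Pr[|\Sigma\cap\mathcal N_i|\le2]\ge1-(\Delta q)^3/6$. These events are all decreasing in $\Sigma$. By Harris's inequality \cite{Har}, the probability of their intersection is at least the product of their probabilities. Therefore
\[
\pi\ge\tfrac12\bigl(1-(\Delta q)^3/6\bigr)^{3m}\ge\tfrac12\exp(-m\Delta^3q^3)\ge\tfrac12\exp(-\gamma mq^2/12).
\]
By Lemma~\ref{lem:seed}, $\pi\theta^{\gamma m}\ge\frac12\exp(\gamma mq^2/12)$. Substitute $q=k/(2h^3m)$ and decrease $c$ if necessary.
\end{proof}

An algorithm \emph{approximates a norm within a factor $f(n)$} if, on tensors of dimension $n$, it returns a number between $1/f(n)$ and $f(n)$ times the norm. We only need it to work on rational tensors whose entries have $O(\log n)$ bits, and we measure its running time in terms of $n$.

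\begin{theorem}\label{thm:main}
Fix $\F$ and either the nuclear or the spectral norm over $\F$. Let the inputs be either the nonnegative symmetric $d$-tensors, for a fixed $d\ge3$, or the doubly nonnegative $4$-tensors.
\begin{enumerate}[\upshape (i)]
\item Let $0\le a<1\le b$. If the norm can be approximated within a factor $\exp(O((\log n)^a))$ in time $\exp(O((\log n)^b))$, then 3SAT with $m_0$ clauses can be decided in time
\[
\exp\bigl(m_0^{b/(2-a)}(\log m_0)^{O(1)}\bigr).
\]
\item Let $B>0$ and $C=B+c_0+3$. If the norm can be approximated within a factor $n^{1/(\log\log n)^C}$ in polynomial time, then 3SAT with $m_0$ clauses can be decided in time $\exp(O(m_0/(\log m_0)^B))$.
\end{enumerate}
\end{theorem}
\begin{proof}
Apply Theorem~\ref{thm:pcp}. We may assume that $m$ is large. For a value $k\le cm$ to be chosen, construct $T$ and $A$ with $q=k/(2N)$. Pad them to dimension $n=m^{c_1k}$, where $c_1$ is a sufficiently large constant integer. This takes time $n^{O(1)}$, and the entries have $O(\log n)$ bits. Put $\Gamma=\frac12\exp(ck^2/m)$. Theorem~\ref{thm:pair}, Lemma~\ref{lem:gap}, and \eqref{eq:dual} give
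\begin{align*}
\varphi_0\text{ satisfiable}&\implies\|T\|_\sigma\ge\Gamma\theta^{N-\gamma m}\quad\text{and}\quad\|A\|_{*,\F}\le Z^{d/2},\\
\varphi_0\text{ unsatisfiable}&\implies\|T\|_\sigma\le\theta^{N-\gamma m}\quad\text{and}\quad\|A\|_{*,\F}\ge\Gamma Z^{d/2}.
\end{align*}
The thresholds are easily computed to within a factor of two. So one call to an algorithm with factor $f(n)$ decides $\varphi_0$, provided that $\log f(n)=o(k^2/m)$ and $k^2/m\to\infty$.

The same holds for doubly nonnegative $4$-tensors. For the nuclear norm, use $A$ with $d=4$ and Corollary~\ref{cor:state}. For the spectral norm, take $T=(t_{\ell ij})$ with $d=3$, and define $Q$ by $Q_{iji'j'}=\sum_\ell t_{\ell ij}t_{\ell i'j'}$. This tensor is doubly nonnegative. The Cauchy--Schwarz inequality gives $\|Q\|_\sigma\le\|T\|_\sigma^2$, and using a maximizer for $T$ in both halves gives equality.

For (i), take $k=\lceil m^{1/(2-a)}(\log m)^2\rceil$, which is $o(m)$ because $a<1$. Then $k^2/m\ge k^a(\log m)^2$, whereas $(\log n)^a\le c_1k^a\log m$. So the condition on $f$ holds. The total running time is $\exp(O((k\log m)^b))$ plus a polynomial in $m_0$, which gives the stated bound.

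For (ii), take $k=\lceil m/(\log m)^{C-2}\rceil$. Then $\log\log n\sim\log m$, and
\[
\frac{k^2}m\ge\frac k{(\log m)^{C-2}}=\frac{\log n}{c_1(\log m)^{C-1}}.
\]
So the condition on $f$ holds again. The running time is $\exp(O(m/(\log m)^{B+c_0}))$ plus a polynomial in $m_0$, and $m=O(m_0(\log m_0)^{c_0})$.
\end{proof}

Since $b/(2-a)<1$ exactly when $a+b<2$, we obtain the following.

\begin{corollary}
Assume weak ETH, and let $\varepsilon>0$. For the norms and inputs of Theorem~\ref{thm:main}, there is no polynomial-time approximation within a factor $\exp((\log n)^{1-\varepsilon})$. There is also no constant-factor approximation in time $\exp(O((\log n)^{2-\varepsilon}))$.
\end{corollary}

Much less than weak ETH suffices to exclude constant factors in polynomial time. By the case $a=0$, $b=1$, such an algorithm would decide 3SAT in time $\exp(\sqrt{m_0}\,(\log m_0)^{O(1)})$.

\section{Separability is hard at any fixed trace distance}\label{sec:sep}

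A large nuclear norm does not by itself force a state to be far from the separable states in trace distance. To prove that $\rho$ is far, we use a second seed and round the resulting tensor to a projector.

\begin{theorem}\label{thm:sep}
Let $0<\delta<1$ and $b\ge1$. Suppose that an algorithm running in time $\exp(O((\log n)^b))$ distinguishes separable states on $\C^n\otimes\C^n$ from states at trace distance at least $\delta$ from every separable state. Then 3SAT with $m_0$ clauses can be decided in time $\exp(m_0^{b/2}(\log m_0)^{O(1)})$.
\end{theorem}
\begin{proof}
Let $d=4$, let $\varphi$ come from Theorem~\ref{thm:pcp}, and put
\[
s=1/\lfloor\sqrt N/\log N\rfloor,\qquad q=2s,\qquad k=\lceil\sqrt N(\log N)^2\rceil.
\]
Then $u=s/(1-s)$, and the dimension is $\exp(\sqrt m\,(\log m)^{O(1)})$. In view of Corollary~\ref{cor:state}, it suffices to show the following. If $\varphi$ is unsatisfiable and $\rho$ is a state, then $\rho$ is at trace distance $1-o(1)$ from every separable state as $N\to\infty$.

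Put $\zeta=\gamma/h^3$, so that $\omega(G)\le(1-\zeta)N$ by Lemma~\ref{lem:omega}. Put
\[
\eta=\zeta/8,\qquad\mu=1+\eta s,\qquad\nu=1-\eta+2\eta s,
\]
and define a seed $\tau$ by
\[
M(\tau)=e_{00}e_{00}^\T+\frac\mu2(e_{01}+e_{10})(e_{01}+e_{10})^\T+\nu e_{11}e_{11}^\T.
\]
We can write $M(\tau)=H^\T H$, where each row of $H$ is a symmetric bilinear form on $\R^2$. By Cauchy--Schwarz, $\|\tau\|_\sigma$ is the maximum of $(z^\T H(x\otimes y))^2$ over real unit vectors $x,y,z$. For fixed $z$ this is the square of a symmetric bilinear form, so we may take $x=y$. Writing $t$ for the square of the second coordinate of $x$, we get
\begin{equation}\label{eq:tau}
\|\tau\|_\sigma=\max_{0\le t\le1}\bigl((1-t)^2+2\mu t(1-t)+\nu t^2\bigr)=\max_{0\le t\le1}(1+2\eta st-\eta t^2)=1+\eta s^2.
\end{equation}

For disjoint sets $U_1,U_2$ whose union is a clique, let
\[
w_{U_1,U_2}=2^{-|U_1|/2}\sum_{S\subseteq U_1}e_{S\cup U_2}\otimes e_{(U_1\setminus S)\cup U_2}.
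\]
These are unit vectors with disjoint supports. Comparing entries shows that
\[
M(\tau[G])=\sum_{U_1,U_2}\mu^{|U_1|}\nu^{|U_2|}\,w_{U_1,U_2}w_{U_1,U_2}^\T.
\]
Put $\Lambda=\exp((1-\zeta/2)\eta s^2N)$. Let $W$ be the orthogonal projector onto the span of those $w_{U_1,U_2}$ for which $\st(U_1\cup U_2)$ is admissible and $\mu^{|U_1|}\nu^{|U_2|}\ge\Lambda$. These vectors lie in $\R^{\mathcal I}\otimes\R^{\mathcal I}$, and $\Lambda W\preceq M(\tau[G])$. By Theorem~\ref{thm:ms} and \eqref{eq:tau}, every separable $\rho'$ satisfies
\begin{equation}\label{eq:sound}
\tr(W\rho')\le\frac{(1+\eta s^2)^{(1-\zeta)N}}\Lambda\le\exp(-\zeta\eta s^2N/2)=o(1),
\end{equation}
since $s^2N\ge(\log N)^2$.

It remains to show that $\tr(W\rho)\ge1-o(1)$. If $\st(U_1\cup U_2)$ is admissible, then \eqref{eq:A} gives
\[
w_{U_1,U_2}^\T M(A)\,w_{U_1,U_2}=(2u)^{|U_1|}u^{2|U_2|}\,p(U_1\cup U_2).
\]
Independently for each site, draw a type $0$, $1$, or $2$, with probabilities
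\[
\frac1{(1+u)^2}=(1-s)^2,\qquad\frac{2u}{(1+u)^2}=2s(1-s),\qquad\frac{u^2}{(1+u)^2}=s^2.
\]
Let $\Sigma_1,\Sigma_2$ be the sets of sites of types $1$ and $2$, and let $L=|\Sigma_1|\log\mu+|\Sigma_2|\log\nu$. By Lemma~\ref{lem:hide}(i) and $Z^2\le(1+u)^{2N}$,
\begin{equation}\label{eq:complete}
\tr(W\rho)\ge\Pr\bigl[\Sigma_1\cup\Sigma_2\text{ is admissible and }L\ge\log\Lambda\bigr].
\end{equation}
Each site lies in $\Sigma_1\cup\Sigma_2$ with probability at most $2s$. So admissibility fails with probability at most $2sN/k+3m(2s\Delta)^3/6=o(1)$.

The variable $L$ is a sum of $N$ independent copies of $\log X$, where $X$ takes the values $1,\mu,\nu$ with the probabilities above. For large $N$ we have $s\le1/2$, and so
\[
\E X=1+\eta s^2,\qquad\E(X-1)^2\le2s(\eta s)^2+s^2\eta^2\le2\eta^2s^2.
\]
As $X\in[1/2,2]$, we have $\log X\ge(X-1)-(X-1)^2$ and $|\log X|\le2|X-1|$. Hence
\[
\E L\ge(1-\zeta/4)\eta s^2N,\qquad\operatorname{Var}L\le8\eta^2s^2N.
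\]
Chebyshev's inequality gives $\Pr[L<\log\Lambda]\le128/(\zeta^2s^2N)=o(1)$. Thus the right-hand side of \eqref{eq:complete} is $1-o(1)$. Together with \eqref{eq:sound}, this gives $\tr(W(\rho-\rho'))\ge1-o(1)$ for every separable $\rho'$.
\end{proof}

\end{document}
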